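\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref,url}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\cone}{cone}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\cL{\mathcal L}
\def\D{\mathbb D}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\one{\mathbf 1}
\def\sB{\mathscr B}
\def\sC{\mathscr C}
\def\sE{\mathscr E}
\def\sM{\mathscr M}
\def\sU{\mathscr U}
\def\sV{\mathscr V}
\def\Sp{\mathrm{Sp}}
\def\Ho{\mathrm{Ho}}
\def\Loc{\mathrm{Loc}^{\otimes}}
\def\op{{\mathrm{op}}}
\def\id{\mathrm{id}}
\def\ins{\mathrm{in}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
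\newtheorem{eg}[thm]{Example}

\title[Morita contexts and localizing subcategories]{Morita contexts for stable derivators and localizing subcategories of spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\D$ be the stable derivator of a rigidly-compactly generated symmetric monoidal $\infty$-category containing a non-zero object whose tensor square is zero. For every countable category $Q$ we construct cocontinuous morphisms
\[
\D^Q\longrightarrow \D\longrightarrow \D^Q
\]
whose composite is the tensor product with a non-zero object. We deduce that the stable homotopy category has a proper class of localizing subcategories, and a proper class of cohomological Bousfield classes. This disproves conjectures of Hovey and of Hovey and Palmieri. We also show that Vop\v{e}nka's principle is equivalent to the statement that every localizing subcategory of spectra is coreflective. The same results hold for the derived category of a polynomial ring in infinitely many variables.
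\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

{\bf Localizing subcategories}, that is, triangulated subcategories closed under coproducts, entered homotopy theory as the classes of acyclic objects in Bousfield's work \cite{Bou79}. In several algebraic situations they have been classified. Neeman \cite{Nee92} did this for the derived category of a commutative Noetherian ring, and Benson, Iyengar and Krause \cite{BIK11} for tensor ideals in the stable module category of a finite group. In both cases the parameters are the subsets of a fixed set.

\smallskip
For the {\bf stable homotopy category}, Ohkawa \cite{Ohk89} proved that the classes of acyclics of homology theories, called Bousfield classes, form a set. Hovey \cite{Hov95} conjectured that the class of acyclics of any cohomology theory is a Bousfield class, and Hovey and Palmieri \cite[\S9]{HP99} conjectured the same for every localizing subcategory. The weaker assertion that there is only a set of localizing subcategories appears in Hovey's problem list \cite{Hov}. Localizing subcategories that are not Bousfield classes were found by Stevenson \cite{Ste14} over absolutely flat rings, and by Wolcott \cite{Wol15} among $H\F_p$-local spectra. Those examples do not give a proper class, and they do not settle the conjectures for spectra.

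\smallskip
A second problem, going back to \cite{HPS97}, asks whether every localizing subcategory is {\bf coreflective}, equivalently, whether it is the aisle of a $t$-structure. Casacuberta, Guti\'errez and Rosick\'y \cite{CGR14} gave a positive answer assuming Vop\v{e}nka's principle, a very strong large cardinal axiom, and left open whether some such axiom is needed. Set theory was known to matter when closure under one of the two shifts is dropped. Stanley \cite{Sta10} found a proper class of $t$-structures on $\mathbf D(\Z)$, and Prze\'zdziecki \cite{Prz14} related non-exact localizations of spectra to large cardinals. Both use large Abelian groups, which by Neeman's theorem generate only a set of localizing subcategories of $\mathbf D(\Z)$.

\smallskip
Our starting point is Virili's {\bf Morita theory for stable derivators} \cite{Vir18}. There, $t$-structures are identified with the coreflective sub-derivators that are closed under extensions, and tilting objects are used to identify a derivator with an algebraic one. The two problems above ask how many shift-invariant sub-derivators of this kind there are, and whether their coreflectivity is automatic. No equivalence with an algebraic derivator is available for spectra. We show that one half of a Morita equivalence exists in great generality, provided it is allowed to hold up to a scalar, and that this is enough to solve both problems.

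\bigskip\noindent
{\bf General setting.}
By a {\bf big tensor category} we mean a compactly generated, presentably symmetric monoidal stable $\infty$-category $\K$ whose compact objects are exactly the dualizable ones. Its derivator is $\D\colon J\mapsto\Ho(\K^J)$, and $\D^Q$ is the derivator of $\K^Q$. A {\bf Morita context} for a small category $Q$, with {\bf multiplier} $Y\in\K$, consists of diagrams $\sC\in\K^{Q^\op}$ and $\sB\in\K^Q$ and an equivalence
\[
\sC(i)\otimes\sB(j)\ \simeq\ \coprod_{Q(i,j)}Y
\]
of diagrams of shape $Q^\op\times Q$. A {\bf square-zero object} is an object $I\neq0$ with $I\otimes I=0$. The Brown--Comenetz dual of the sphere is one. They also exist over many non-Noetherian rings, as in \cite{Nee00,DP08}.

\bigskip\noindent
{\bf Main results.}
The first theorem says that a single square-zero object forces a derivator to contain all of its countable shifts, up to a multiplier.

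\medskip\noindent
{\bf Theorem A} (Theorem \ref{thm:context}){\bf .}
{\em The following are equivalent for a big tensor category $\K$:
\begin{enumerate}
\item $\K$ has a square-zero object;
\item every countable category $Q$ has a Morita context with non-zero multiplier.
\end{enumerate}
A Morita context with multiplier $Y$ induces cocontinuous morphisms $\Phi\colon\D^Q\to\D$ and $\Psi\colon\D\to\D^Q$ with $\Psi\Phi\cong Y\otimes-$.}

\medskip
The proof starts from an elementary device. To make a tensor $c\otimes b$ vanish, make $c$ divisible by a scalar $x$ and make $x$ annihilate $b$. If $x^2=0$, nothing else is lost, up to multiplication by $x$. A square-zero object supplies an infinite sequence of such scalars, in a generalized sense, with non-zero products. We use them to turn the diagonal bimodule of $Q$ into an external tensor product.

We then take for $Q$ a free monoid. Over a free ring we construct large families of Abelian subcategories closed under extensions and coproducts, and we transport them to $\K$.

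\medskip\noindent
{\bf Theorem B} (Theorem \ref{thm:class} and Corollary \ref{cor:bousfield}){\bf .}
{\em Let $\K$ be a big tensor category with a square-zero object. For every set $A$ there are objects $X_a$, for $a\in A$, none of which lies in the localizing ideal generated by the others. Hence $\K$ has a proper class of localizing ideals. It also has a proper class of cohomological Bousfield classes, and these are not all Bousfield classes.}

\medskip
Theorem B uses no set-theoretic hypothesis. For the second problem we determine exactly which hypothesis is needed.

\medskip\noindent
{\bf Theorem C} (Theorem \ref{thm:vopenka}){\bf .}
{\em Let $\K$ be a big tensor category with a square-zero object. The following are equivalent:
\begin{enumerate}
\item Vop\v{e}nka's principle holds;
\item every localizing subcategory of $\K$ is coreflective;
\item every localizing ideal of $\K$ is coreflective.
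\end{enumerate}}

\medskip
Here (1)$\Rightarrow$(2) is the theorem of \cite{CGR14}, and the new implication is (3)$\Rightarrow$(1). In the motivating cases we obtain the following.

\medskip\noindent
{\bf Theorem D} (Corollary \ref{cor:spectra}){\bf .}
{\em Let $\mathcal T$ be the stable homotopy category, its localization at a prime, or the derived category of $k[x_1,x_2,\dots]$ for a field $k$. Then:
\begin{enumerate}
\item $\mathcal T$ has a proper class of localizing subcategories, each generated by one object;
\item some cohomological Bousfield class of $\mathcal T$ is not a Bousfield class;
\item all localizing subcategories of $\mathcal T$ are coreflective if and only if Vop\v{e}nka's principle holds.
\end{enumerate}}

\section{Generalities and preliminaries}

\subsection{Preliminaries and notation}

We use $\infty$-categories as in \cite{Lur09,Lur17}. An equation between morphisms is understood in the homotopy category of the $\infty$-category where they live, and $[X,Y]$ denotes the set of homotopy classes of maps.

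\medskip\noindent
\textbf{Sets and classes.}
We work in von Neumann--Bernays--G\"odel set theory with global choice. A graph is a set with a binary relation. A family of graphs is {\bf rigid} if there are no morphisms between different members and each member has only the identity endomorphism. Rigid families indexed by any given set exist, because every small discrete category embeds fully in the category of graphs \cite[Thm.\,2.65]{AR94}. {\bf Vop\v{e}nka's principle} states that no rigid family is indexed by a proper class \cite[Ch.\,6]{AR94}.

\medskip\noindent
\textbf{Localizing ideals.}
Let $\K$ be a big tensor category, with unit $\one$ and internal hom $\hom(-,-)$. The dual of a compact object $F$ is denoted by $F^\vee$. A {\bf localizing ideal} is a localizing subcategory closed under tensoring with all objects. It suffices to check this for compact objects, and it is automatic when $\one$ generates $\K$. We write $\Loc(\mathcal X)$ for the smallest localizing ideal containing $\mathcal X$.

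A localizing subcategory is {\bf coreflective} if its inclusion in $\Ho(\K)$ has a right adjoint. This holds for $\Loc(\mathcal X)$ whenever $\mathcal X$ is a set \cite{Nee01}. For $E\in\K$, the localizing ideals
\[
\{X: E\otimes X=0\}\qquad\text{and}\qquad\{X:\hom(X,E)=0\}
\]
are the {\bf Bousfield class} and the {\bf cohomological Bousfield class} of $E$. The Bousfield classes of $\K$ form a set \cite{Ohk89,IK13}.

\medskip\noindent
\textbf{Coends.}
If $A$ is a set or a spectrum and $X$ is an object of a presentable stable $\infty$-category, $A\cdot X$ denotes their tensor. The {\bf diagonal} of a small category $P$ is the diagram
\[
\Delta_P\colon P^\op\times P\to\Sp,\qquad (i,j)\mapsto\Sigma^\infty_+P(i,j).
\]
Coends are homotopy coends, that is, colimits over the twisted arrow category, and $\ins_e$ denotes the structure map at an object $e$. We use the co-Yoneda formula
\begin{equation}\label{eq:coyoneda}
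\int^{i\in P}\Delta_P(i,j)\cdot\sV(i)\simeq\sV(j).
\end{equation}
A coend over a finite poset is a finite colimit, so it preserves compactness.

\subsection{External products}

Let $\M:=\K\otimes\K$ be the tensor product of presentable $\infty$-categories \cite[\S4.8.1]{Lur17}, and write $X\boxtimes Y\in\M$ for the external product. Then $\M$ is a big tensor category. Multiplication is a cocontinuous symmetric monoidal functor
\[
\mu\colon\M\to\K,\qquad \mu(X\boxtimes Y)=X\otimes Y,
\]
which preserves compact objects. We apply $\mu$ to diagrams pointwise.

For small categories $J$ and $J'$ we have $\K^J\otimes\K^{J'}\simeq\M^{J\times J'}$. The external product of $\sC\in\K^J$ and $\sB\in\K^{J'}$ is the diagram $(j,j')\mapsto\sC(j)\boxtimes\sB(j')$, and we put
\[
\sC\otimes\sB:=\mu(\sC\boxtimes\sB)\in\K^{J\times J'}.
\]
External products of compact objects are compact. Pointwise tensoring with a compact object of $\K$, or of $\M$, preserves compact diagrams.

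The next lemma presents any map out of an external product as a retract of a structure map of a finite coend.

\begin{lem}\label{lem:coend}
Let $\sC\in\K^J$, $\sB\in\K^{J'}$ and $\sE\in\M^{J\times J'}$ be compact objects, and let $a\colon\sC\boxtimes\sB\to\sE$ be a map. Then there are a finite poset $P$, an element $e\in P$, functors $\sU\colon P^\op\to\K^J$ and $\sV\colon P\to\K^{J'}$ with compact values, and maps
\[
f\colon\sC\to\sU(e),\qquad f'\colon\sB\to\sV(e),\qquad
\sE\overset{s}{\longrightarrow}\int^{q\in P}\sU(q)\boxtimes\sV(q)\overset{r}{\longrightarrow}\sE,
\]
such that $rs=\id$ and $sa=\ins_e\circ(f\boxtimes f')$.
\end{lem}
\begin{proof}
Let $\mathcal A$ and $\mathcal A'$ be the $\infty$-categories of compact objects of $\K^J$ and $\K^{J'}$. Then $\K^J$ and $\K^{J'}$ are accessible localizations of the $\infty$-categories of presheaves of spaces on $\mathcal A$ and $\mathcal A'$. So $\M^{J\times J'}$ is a localization of presheaves on $\mathcal A\times\mathcal A'$, and the localization functor sends the presheaf represented by $(c,b)$ to $c\boxtimes b$. Every presheaf is the colimit of the representables over it. Hence
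\[
\sE\simeq\colim_{\mathcal J}c\boxtimes b,
\]
where $\mathcal J$ is the essentially small $\infty$-category of triples $(c,b,c\boxtimes b\to\sE)$.

There is a cofinal functor $\widetilde P\to\mathcal J$ from a poset \cite[\S4.2.3]{Lur09}; write $p\mapsto(c_p,b_p)$ for it. By cofinality, the object $(\sC,\sB,a)$ of $\mathcal J$ maps to the image of some $e\in\widetilde P$. This gives maps $f_0\colon\sC\to c_e$ and $f'\colon\sB\to b_e$ such that $f_0\boxtimes f'$ is a map over $\sE$.

The object $\sE$ is the filtered colimit of the objects $\sE_P:=\colim_{p\in P}c_p\boxtimes b_p$, where $P$ runs over the finite full subposets containing $e$. Since $\sE$ is compact, the map $r\colon\sE_P\to\sE$ has a section $s$ for some $P$. The two maps $sa$ and $\ins_e(f_0\boxtimes f')$ from $\sC\boxtimes\sB$ to $\sE_P$ agree after composition with $r$. Their source is compact, so they agree after enlarging $P$.

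Finally, put $\sV(q):=b_q$ and $\sU(q):=\colim_{p\in P}P(q,p)\cdot c_p$. By \eqref{eq:coyoneda},
\[
\int^{q}\sU(q)\boxtimes\sV(q)\simeq\colim_{p\in P}\ c_p\boxtimes\int^qP(q,p)\cdot b_q\simeq\sE_P.
\]
Under this equivalence, the structure map $c_e\boxtimes b_e\to\sE_P$ is the composite of $c_e\boxtimes b_e\to\sU(e)\boxtimes\sV(e)$ with $\ins_e$. So we can take for $f$ the composite of $f_0$ with $c_e\to\sU(e)$.
\end{proof}

\section{Splitting the diagonal of a finite poset}\label{sec:split}

In this section we show that the identity of the diagonal of a finite poset factors through an external product, after multiplication by a suitable scalar. We treat the poset $\{0<1\}$ by hand and obtain all other finite posets from it.

\medskip\noindent
\textbf{Setting for Section \ref{sec:split}.}
Let $\K$ be a big tensor category with a square-zero object $I$. There is a compact $F$ with $[F,I]\neq0$. Replacing $I$ by $F^\vee\otimes I$, we may and do fix a non-zero map $\iota\colon\one\to I$.

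\subsection{Live maps}

\begin{defn}
A map $y\colon\one\to V$ with $V$ compact is {\bf live} if $\iota$ factors through it.
\end{defn}

Live maps are non-zero, and $\id_\one$ is live. The following lemma is the only place where the equation $I\otimes I=0$ is used.

\begin{lem}\label{lem:live}
Let $y\colon\one\to V$ be live. There is a map $u\colon\one\to F$, with $F$ compact, such that $y\otimes w$ is live, where $w$ is the composite
\[
\one\overset{u}{\longrightarrow}F\longrightarrow\cone\big(F^\vee\overset{u^\vee}{\longrightarrow}\one\overset{u}{\longrightarrow}F\big).
\]
\end{lem}
\begin{proof}
Choose $\chi\colon V\to I$ with $\chi y=\iota$, and write $V^\vee\otimes I$ as a filtered colimit of compact objects. The transpose $\one\to V^\vee\otimes I$ of $\chi$ factors through one of them, say as
\[
\one\overset{u}{\longrightarrow}F\overset{k}{\longrightarrow}V^\vee\otimes I.
\]
The map $\chi\otimes u\colon V\to I\otimes F$ becomes zero in the colimit $I\otimes V^\vee\otimes I=0$. Since $V$ is compact, we can pass to a later stage and assume that $\chi\otimes u=0$. By duality,
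\[
\chi\circ(V\otimes u^\vee)=0\colon V\otimes F^\vee\to I.
\]
The transpose $k'\colon V\otimes F\to I$ of $k$ satisfies $k'\circ(V\otimes u)=\chi$. Hence $k'\circ(V\otimes uu^\vee)=0$, and $k'$ extends to a map $\chi'\colon V\otimes\cone(uu^\vee)\to I$. Then $\chi'\circ(y\otimes w)=\chi y=\iota$.
\end{proof}

\subsection{Splittings}

\begin{defn}\label{def:split}
Let $P$ be a finite poset and let $e\in P$. A {\bf splitting} of $(P,e)$ consists of
\begin{itemize}
\item functors $\gamma\colon P\to\K$ and $\delta\colon P^\op\to\K$ with compact values, for which we define $G\in\M^{P^\op\times P}$ by $G(i,j):=\gamma(j)\boxtimes\delta(i)$;
\item a compact object $W\in\M$ and a map $w\colon\one\to\mu W$, called the {\bf scalar} of the splitting;
\item a map $\alpha\colon G\to\Delta_P\cdot W$ in $\M^{P^\op\times P}$, and a map $\beta\colon\Delta_P\cdot\one\to\mu G$ in $\K^{P^\op\times P}$,
\end{itemize}
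subject to two conditions:
\begin{enumerate}
\item[\rm(S.1)] $\mu(\alpha)\circ\beta=\Delta_P\cdot w$;
\item[\rm(S.2)] $\beta(e,e)=g\otimes d$ for some maps $g\colon\one\to\gamma(e)$ and $d\colon\one\to\delta(e)$.
\end{enumerate}
\end{defn}

The map $\alpha$ is required to exist before applying $\mu$. This is what will allow us to apply Lemma \ref{lem:coend} repeatedly.

\begin{prop}\label{prop:split}
Let $P$ be a finite poset, let $e\in P$, and let $y$ be a live map. Then $(P,e)$ has a splitting with scalar $w$ such that $y\otimes w$ is live.
\end{prop}
\begin{proof}
$\bullet$ {\bf The case $P=\{0<1\}$ and $e=0$.} Choose $u\colon\one\to F$ as in Lemma \ref{lem:live}. Let $\gamma$ be the arrow $u$ and let $\delta(i):=\gamma(i)^\vee$. The square $P^\op\times P$ has initial vertex $(1,0)$ and terminal vertex $(0,1)$. Put
\[
W:=\cone\big(G(1,0)\to G(0,1)\big)=\cone\big(u\boxtimes u^\vee\colon\one\boxtimes F^\vee\to F\boxtimes\one\big).
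\]
Then $\mu W=\cone(uu^\vee)$, and we take for $w$ the map in Lemma \ref{lem:live}.

For any object $Z$, the square $\Delta_P\cdot Z$ is the fibre of the map from the constant square $Z$ to the right Kan extension of $Z$ from the initial vertex. Hence, for every square $L$, there is a natural equivalence
\begin{equation}\label{eq:square}
\Map(L,\Delta_P\cdot Z)\simeq\Map\big(\cone(L(1,0)\to L(0,1)),Z\big).
\end{equation}
Restriction to $L(0,1)$ on the right corresponds to evaluation at $(0,1)$ on the left. Let $\alpha$ correspond to $\id_W$.

We have $\mu G(i,j)=\hom(\gamma(i),\gamma(j))$, so maps $\Delta_P\cdot\one\to\mu G$ are natural transformations $\gamma\to\gamma$. Let $\beta$ be the identity transformation. Then $\beta(0,0)=\id_\one$, which gives (S.2), and $\beta(0,1)=u$. Thus the component of $\mu(\alpha)\beta$ at $(0,1)$ is $w$. By \eqref{eq:square} with $L=\Delta_P\cdot\one$, a map $\Delta_P\cdot\one\to\Delta_P\cdot\mu W$ is determined by that component. This gives (S.1).

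\smallskip\noindent
$\bullet$ {\bf The case $P=\{0<1\}$ and $e=1$.} Let $\sigma$ be the automorphism of $\M$ that exchanges the two factors, so that $\mu\sigma\simeq\mu$. Starting from the previous splitting, put $\gamma'(j):=\delta(1-j)$ and $\delta'(i):=\gamma(1-i)$. Then
\[
G'(i,j)=\sigma G(1-j,1-i)\qquad\text{and}\qquad\Delta_P(i,j)=\Delta_P(1-j,1-i).
\]
After this reindexing, $\sigma W$, $\sigma\alpha$ and $\beta$ form a splitting of $(P,1)$ with the same scalar.

\smallskip\noindent
$\bullet$ {\bf Products.} Given splittings of $(P,e)$ and $(P',e')$, tensor all the data together. Since $\Delta_{P\times P'}$ is the external smash product of $\Delta_P$ and $\Delta_{P'}$, and $\mu$ is symmetric monoidal, the result is a splitting of $(P\times P',(e,e'))$ with scalar $w\otimes w'$. If the proposition holds for both factors, choose first $w$ with $y\otimes w$ live, and then $w'$ with $(y\otimes w)\otimes w'$ live. By induction, the proposition holds for every vertex of every cube $\{0<1\}^n$.

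\smallskip\noindent
$\bullet$ {\bf The general case.} The map $p\mapsto\{q:q\leq p\}$ embeds $P$ as a full subposet of the cube of its subsets. The diagonal of the cube restricts to $\Delta_P$. So a splitting of the cube at the image of $e$ restricts to a splitting of $(P,e)$ with the same scalar.
\end{proof}

\section{Construction of Morita contexts}\label{sec:context}

In this section we combine Lemma \ref{lem:coend} and Proposition \ref{prop:split} into a step that can be iterated. The iteration interleaves a sequence of external products with a sequence of multiples of a given diagram, and Theorem A follows by passing to the colimit.

\medskip\noindent
\textbf{Setting for Section \ref{sec:context}.}
Except in Theorem \ref{thm:context}, we keep $\K$, $I$ and $\iota$ as in Section \ref{sec:split}, and we fix small categories $J$ and $J'$.

\subsection{The inductive step}

\begin{prop}\label{prop:step}
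Let $\sC\in\K^J$, $\sB\in\K^{J'}$ and $\sE\in\M^{J\times J'}$ be compact, let $a\colon\sC\boxtimes\sB\to\sE$ be a map, and let $y$ be live. Then there are
\begin{itemize}
\item maps $t\colon\sC\to\sC'$ and $t'\colon\sB\to\sB'$ with compact targets;
\item a compact $W\in\M$ and a map $w\colon\one\to\mu W$ with $y\otimes w$ live;
\item maps $b\colon\mu\sE\to\sC'\otimes\sB'$ and $a'\colon\sC'\boxtimes\sB'\to\sE\otimes W$,
\end{itemize}
such that
\[
b\circ\mu(a)=t\otimes t'\qquad\text{and}\qquad\mu(a')\circ b=\id_{\mu\sE}\otimes w.
\]
\end{prop}
\begin{proof}
Choose $P$, $e$, $\sU$, $\sV$, $f$, $f'$, $r$ and $s$ as in Lemma \ref{lem:coend}, and write $\sE_P$ for the coend that appears there. Choose a splitting of $(P,e)$ with $y\otimes w$ live, in the notation of Definition \ref{def:split}. Define functors
\begin{align*}
T&\colon\M^{P^\op\times P}\to\M^{J\times J'},& T(L)&:=\int^{i,j}\big(\sU(j)\boxtimes\sV(i)\big)\otimes L(i,j),\\
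\overline T&\colon\K^{P^\op\times P}\to\K^{J\times J'},& \overline T(L)&:=\int^{i,j}\big(\sU(j)\otimes\sV(i)\big)\otimes L(i,j).
\end{align*}
Then $\mu T\simeq\overline T\mu$. By \eqref{eq:coyoneda} there are equivalences $T(\Delta_P\cdot Z)\simeq\sE_P\otimes Z$ and $\overline T(\Delta_P\cdot Z)\simeq\mu\sE_P\otimes Z$, natural in $Z$ and compatible with $\mu$. Since $\boxtimes$ preserves colimits in each variable, $T(G)\simeq\sC'\boxtimes\sB'$ for the compact objects
\[
\sC':=\int^j\sU(j)\otimes\gamma(j)\qquad\text{and}\qquad\sB':=\int^i\sV(i)\otimes\delta(i).
\]
Put
\[
a':=(r\otimes W)\circ T(\alpha)\qquad\text{and}\qquad b:=\overline T(\beta)\circ\mu(s).
\]
By (S.1) we have $\mu T(\alpha)\circ\overline T(\beta)=\id_{\mu\sE_P}\otimes w$. Together with $rs=\id$, this gives $\mu(a')b=\id_{\mu\sE}\otimes w$.

For the other equation, consider the structure map at $i=j=e$,
\[
\big(\sU(e)\otimes\sV(e)\big)\otimes L(e,e)\longrightarrow\overline T(L).
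\]
It is natural in $L$. For $L=\Delta_P\cdot\one$ it is $\mu(\ins_e)$. For $L=\mu G$ it is the tensor product of the structure maps $\sU(e)\otimes\gamma(e)\to\sC'$ and $\sV(e)\otimes\delta(e)\to\sB'$. Define
\[
t\colon\sC\xrightarrow{f\otimes g}\sU(e)\otimes\gamma(e)\to\sC',\qquad
t'\colon\sB\xrightarrow{f'\otimes d}\sV(e)\otimes\delta(e)\to\sB'.
\]
Naturality with respect to $\beta$, and (S.2), give
\[
b\circ\mu(a)=\overline T(\beta)\circ\mu(\ins_e)\circ(f\otimes f')=t\otimes t'.\qedhere
\]
\end{proof}

\subsection{Passing to the colimit}

\begin{thm}\label{thm:decompose}
Let $\sE\in\Sp^{J\times J'}$ be the colimit of a sequence of compact objects. Then there are $\sC\in\K^J$, $\sB\in\K^{J'}$ and a non-zero $Y\in\K$ with $\sC\otimes\sB\simeq\sE\cdot Y$ in $\K^{J\times J'}$.
\end{thm}
\begin{proof}
Write $\sE$ as the colimit of maps $j_n\colon\sE_n\to\sE_{n+1}$ between compact objects. We construct compact objects $\sC_n\in\K^J$, $\sB_n\in\K^{J'}$ and $Z_n\in\M$, live maps $y_n\colon\one\to\mu Z_n$, and maps
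\[
a_n\colon\sC_n\boxtimes\sB_n\to\sE_n\cdot Z_n.
\]
Start with $\sC_0=0$, $\sB_0=0$, $Z_0=\one\boxtimes\one$ and $y_0=\id$. The object $\sE_n\cdot Z_n$ is compact, so Proposition \ref{prop:step} applies to $a_n$ and $y_n$. It yields maps $t_n\colon\sC_n\to\sC_{n+1}$ and $t_n'\colon\sB_n\to\sB_{n+1}$, together with $W_n$, $w_n$, $b_n$ and $a'_n$. Put
\[
Z_{n+1}:=Z_n\otimes W_n,\qquad y_{n+1}:=y_n\otimes w_n,\qquad a_{n+1}:=(j_n\cdot Z_{n+1})\circ a_n'.
\]

Writing $Y_n:=\mu Z_n$, we obtain a sequence in $\K^{J\times J'}$:
\[
\sC_0\otimes\sB_0\xrightarrow{\mu a_0}\sE_0\cdot Y_0\xrightarrow{b_0}\sC_1\otimes\sB_1\xrightarrow{\mu a_1}\sE_1\cdot Y_1\xrightarrow{b_1}\cdots
\]
Its composites of length two are $t_n\otimes t_n'$ and $j_n\cdot(Y_n\otimes w_n)$. The colimit of a sequence depends only on the homotopy classes of its consecutive maps. Computing it along the two subsequences gives
\[
(\colim_n\sC_n)\otimes(\colim_n\sB_n)\simeq\sE\cdot Y,\qquad Y:=\colim_nY_n.
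\]
The maps $y_n$ are compatible and non-zero, and $\one$ is compact. Hence $Y\neq0$.
\end{proof}

\begin{thm}\label{thm:context}
The following are equivalent for a big tensor category $\K$:
\begin{enumerate}
\item $\K$ has a square-zero object;
\item for every countable category $Q$ there are $\sC\in\K^{Q^\op}$, $\sB\in\K^Q$ and a non-zero $Y\in\K$ with $\sC\otimes\sB\simeq\Delta_Q\cdot Y$.
\end{enumerate}
In the situation of (2), the cocontinuous functors
\[
\Phi\colon\K^Q\to\K,\quad\sM\mapsto\int^{i\in Q}\sC(i)\otimes\sM(i),\qquad\quad\Psi\colon\K\to\K^Q,\quad X\mapsto\sB\otimes X
\]
satisfy $\Psi\Phi\simeq Y\otimes-$, and so do the induced morphisms of derivators.
\end{thm}
\begin{proof}
(1)$\Rightarrow$(2). By \eqref{eq:coyoneda}, $\Delta_Q\simeq\int^q\Sigma^\infty_+\big(Q(-,q)\times Q(q,-)\big)$. This is a colimit of compact objects of $\Sp^{Q^\op\times Q}$, indexed by a countable simplicial set. Such a simplicial set is the union of a sequence of finite ones. So $\Delta_Q$ is a sequential colimit of compact objects, and Theorem \ref{thm:decompose} applies.

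(2)$\Rightarrow$(1). Take for $Q$ the discrete category $\{1,2\}$. Then
\[
Y\otimes Y\simeq\sC(1)\otimes\sB(1)\otimes\sC(2)\otimes\sB(2),
\]
which vanishes because $\sC(1)\otimes\sB(2)=0$.

For the last assertion, $\Psi\Phi(\sM)(j)\simeq\int^i\Delta_Q(i,j)\cdot Y\otimes\sM(i)\simeq Y\otimes\sM(j)$, naturally in $j$ and $\sM$.
\end{proof}

\section{Wide subcategories over a free ring}\label{sec:wide}

In this section we construct the subcategories that will be transported along a Morita context. Ringel \cite{Rin76} observed that the finite extensions of pairwise orthogonal bricks form an Abelian subcategory. This fails for transfinite extensions, as the non-zero maps $\Q\to\Z/p^\infty$ show. We prove that it remains true for bricks that are complete with respect to a non-central operator. The main step is a convergence argument of the kind used by Chase \cite{Cha62}.

\medskip\noindent
\textbf{Setting for Section \ref{sec:wide}.}
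Let $\kappa$ be a prime field and let $R:=\Z\langle x,x',z_0,\dots,z_5\rangle$ be the free associative ring on eight generators. Modules are left modules.

\subsection{Complete bricks}

A {\bf $4$-subspace system} over $\kappa$ is a vector space $V$ with four subspaces $V_1,\dots,V_4$. Morphisms are linear maps respecting the subspaces. We use the following theorem of G\"obel and Prze\'zdziecki.

\begin{thm}[\cite{GP14}]\label{thm:GP}
For every field $\kappa$ there is a functor $\mathsf G$ from graphs to $4$-subspace systems over $\kappa$ such that, for all graphs $\Gamma$ and $\Gamma'$, the morphisms $\mathsf G(f)$ with $f\colon\Gamma\to\Gamma'$ form a $\kappa$-basis of $\Hom(\mathsf G\Gamma,\mathsf G\Gamma')$.
\end{thm}

\begin{lem}\label{lem:bricks}
Let $A$ be a set or a class indexing a rigid family of graphs. Then there are $R$-modules $M_a$, for $a\in A$, whose underlying groups are $\kappa$-vector spaces, such that
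\begin{enumerate}
\item $\Hom_R(M_a,M_a)=\kappa$, and $\Hom_R(M_a,M_b)=0$ for $a\neq b$;
\item $x$ acts injectively on $M_a$, and $M_a\to\varprojlim_nM_a/x^nM_a$ is bijective.
\end{enumerate}
\end{lem}
\begin{proof}
Let $(V;V_1,\dots,V_4)$ be the image of the $a$-th graph under $\mathsf G$, and put $N_a:=V\oplus V_1\oplus\dots\oplus V_4$. Let $z_0,\dots,z_4$ act as the five projections, and let
\[
z_5(v,v_1,\dots,v_4):=(v_1+\dots+v_4,0,0,0,0).
\]
Since $\kappa$ is a prime field, the additive maps $N_a\to N_b$ commuting with the $z_i$ are exactly the morphisms of $4$-subspace systems.

Put $M_a:=\prod_{n\in\N}N_a$. Let the $z_i$ act coordinatewise, and let
\[
x(m_0,m_1,\dots):=(0,m_0,m_1,\dots),\qquad x'(m_0,m_1,\dots):=(m_1,m_2,\dots).
\]
Then (2) is clear. The operator $(1-xx')x'^{\,n}$ sends $(m_0,m_1,\dots)$ to $(m_n,0,0,\dots)$. Hence an $R$-linear map $M_a\to M_b$ acts in all coordinates by one and the same map $N_a\to N_b$, which commutes with the $z_i$. Now (1) follows from Theorem \ref{thm:GP}.
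\end{proof}

\subsection{Filtered modules}

Fix a family $(M_a)_{a\in A}$ as in Lemma \ref{lem:bricks}.

\begin{defn}
Let $S\subseteq A$. An {\bf $S$-filtration} of a module $N$ is an increasing chain of submodules $(N_\xi)_{\xi\leq\tau}$, indexed by an ordinal, such that $N_0=0$, $N_\tau=N$, $N_\lambda=\bigcup_{\xi<\lambda}N_\xi$ for limit $\lambda$, and each $N_{\xi+1}/N_\xi$ is zero or isomorphic to some $M_a$ with $a\in S$. We write $\Filt(S)$ for the class of modules that have an $S$-filtration.
\end{defn}

The class $\Filt(S)$ is closed under extensions and coproducts, and it contains the quotients $N/N_\xi$.

\begin{lem}\label{lem:separated}
If $N\in\Filt(A)$, then $x$ acts injectively on $N$ and $\bigcap_nx^nN=0$.
\end{lem}
\begin{proof}
Let $0\neq v\in N$ and choose $\xi$ with $v\in N_{\xi+1}\setminus N_\xi$. Since $x$ is injective on $N_{\xi+1}/N_\xi$, we have $xv\neq0$. This proves the first assertion. If $v=x^nv'$, then $v'\in N_{\xi+1}$, by the first assertion for $N/N_{\xi+1}$. So the non-zero class of $v$ lies in $x^n(N_{\xi+1}/N_\xi)$, and this cannot hold for all $n$.
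\end{proof}

\begin{lem}\label{lem:small}
Let $(N_\xi)_{\xi\leq\tau}$ be an $S$-filtration of $N$ and let $f\colon M_a\to N$ be non-zero. Then $a\in S$, the map $f$ is injective, and $N_{\xi+1}=N_\xi\oplus f(M_a)$ for some $\xi$.
\end{lem}
\begin{proof}
Write $M:=M_a$ and $K_\xi:=f^{-1}(N_\xi)$. The $K_\xi$ form a continuous chain, and $M/K_\xi$ embeds in $N/N_\xi$. By Lemma \ref{lem:separated}, $x$ is injective on $M/K_\xi$, and $K_\xi=\bigcap_n(K_\xi+x^nM)$ is closed in the $x$-adic topology.

We claim that $K_\xi\neq K_{\xi+1}$ for only finitely many $\xi$. Otherwise choose ordinals $\xi_0<\xi_1<\cdots$, with supremum $\lambda$, and elements $m_n\in K_{\xi_n+1}\setminus K_{\xi_n}$. By the previous paragraph, we can choose recursively integers $0=r_0<r_1<\cdots$ such that
\begin{equation}\label{eq:escape}
x^{r_n}m_n\notin K_{\xi_n}+x^{r_{n+1}}M.
\end{equation}
The series $m:=\sum_nx^{r_n}m_n$ converges in $M$. Its partial sums lie in the closed submodule $K_\lambda=\bigcup_nK_{\xi_n}$, so $m\in K_{\xi_n}$ for some $n$. The terms before the $n$-th lie in $K_{\xi_n}$, and the sum of the terms after it lies in $x^{r_{n+1}}M$. This contradicts \eqref{eq:escape} and proves the claim.

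Since $K_0\neq M=K_\tau$, there is a last $\xi$ with $K_\xi\neq K_{\xi+1}$, and then $K_{\xi+1}=M$. So $f$ induces a non-zero map $M\to N_{\xi+1}/N_\xi$. By Lemma \ref{lem:bricks}(1), $a\in S$ and this map is an isomorphism.
\end{proof}

\begin{prop}\label{prop:wide}
Let $S$ and $S'$ be subclasses of $A$.
\begin{enumerate}
\item Kernels and cokernels of maps between modules in $\Filt(S)$ lie in $\Filt(S)$.
\item If $S\cap S'=\emptyset$, every map from a module in $\Filt(S')$ to a module in $\Filt(S)$ is zero.
\end{enumerate}
\end{prop}
\begin{proof}
Let $f\colon N'\to N$ be a map between modules with filtrations $(N'_\eta)$ and $(N_\xi)$. Put $B_\eta:=f(N'_\eta)$, and let
\[
f_\eta\colon N'_{\eta+1}/N'_\eta\to N/B_\eta
\]
be the induced map. Its image is $B_{\eta+1}/B_\eta$.

(1) The images of the $N_\xi$ form a continuous chain in $N/B_\eta$. Its $\xi$-th factor is the quotient of $N_{\xi+1}/N_\xi$ by
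\[
D_{\xi,\eta}:=\big(N_{\xi+1}\cap(N_\xi+B_\eta)\big)/N_\xi.
\]
We show by induction on $\eta$ that each $D_{\xi,\eta}$ is either zero or all of $N_{\xi+1}/N_\xi$. In particular, the chain is an $S$-filtration of $N/B_\eta$.

This is clear for $\eta=0$. If $\eta$ is a limit, $D_{\xi,\eta}$ is the union of the earlier $D_{\xi,\eta'}$. For the successor step we may assume that $f_\eta\neq0$. By Lemma \ref{lem:small}, applied to the filtration of $N/B_\eta$, the submodule $B_{\eta+1}/B_\eta$ is a complement of one term in the next. Dividing by it kills that factor and leaves the others unchanged. This completes the induction, so the cokernel of $f$ lies in $\Filt(S)$.

The submodules $\ker(f)\cap N'_\eta$ form a continuous chain with factors $\ker(f_\eta)$. By Lemma \ref{lem:small}, each $f_\eta$ is zero or injective. So this chain is an $S$-filtration of $\ker(f)$.

(2) If $B_\eta=0$, then $f_\eta=0$ by Lemma \ref{lem:small}. By induction, all the $B_\eta$ vanish.
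\end{proof}

\section{Applications to localizing subcategories}\label{sec:appl}

In this last section we combine Theorem \ref{thm:context} with Proposition \ref{prop:wide} to prove Theorems B, C and D.

\medskip\noindent
\textbf{Setting for Section \ref{sec:appl}.}
Let $\K$ be a big tensor category with a square-zero object. Let $Q$ be the free monoid on the eight generators of $R$, viewed as a category with one object. Choose $\sC$, $\sB$, $Y$, $\Phi$ and $\Psi$ as in Theorem \ref{thm:context}.

If the cone $Y/p$ of multiplication by $p$ is non-zero for some prime $p$, we replace $\sC$ by $\sC/p$, hence $Y$ by $Y/p$, and put $\kappa:=\F_p$. All the groups $[F,Y]$ are then annihilated by $p^2$. Otherwise all these groups are rational vector spaces, and we put $\kappa:=\Q$.

\subsection{Transport along the Morita context}

For a compact object $F\in\K$, put
\[
H_F(X):=[F,\Psi X],
\]
where we evaluate $\Psi X$ at the unique object of $Q$. The action of $Q$ makes this group an $R$-module. Thus $H_F$ is a homological functor from $\Ho(\K)$ to $R$-modules, and it preserves coproducts.

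\begin{prop}\label{prop:transport}
Let $(M_a)_{a\in A}$ be as in Lemma \ref{lem:bricks}.
\begin{enumerate}
\item For each subclass $S\subseteq A$, the following is a localizing ideal:
\[
\cL_S:=\{X\in\K: H_F(X)\in\Filt(S)\text{ for all compact }F\}.
\]
\item There are objects $X_a\in\cL_{\{a\}}$, for $a\in A$, and a compact object $F_0$ such that $H_{F_0}(X_a)\neq0$ for all $a$.
\item For these objects, $X_a\in\cL_S$ if and only if $a\in S$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The class $\cL_S$ is closed under coproducts and under both shifts. It is closed under cones by the long exact sequence, since $\Filt(S)$ is closed under kernels, cokernels and extensions. It is an ideal because $H_F(X\otimes F')\cong H_{F\otimes F'^\vee}(X)$ for compact $F'$.

(2) Suppose first that $\kappa=\F_p$. Choose a basis of $M_a$, and lift the eight operators to the free Abelian group $\widetilde M_a$ on this basis. Since $R$ is free, $\widetilde M_a$ becomes an $R$-module with $\widetilde M_a/p\cong M_a$. Realize the lifted operators by endomorphisms of the corresponding wedge of $0$-spheres. Since $Q$ is free, this gives a diagram $\sM_a\in\Sp^Q$. If $\kappa=\Q$, put $\widetilde M_a:=M_a$ and use a wedge of rational $0$-spheres instead.

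Let $X_a:=\Phi(\sM_a\cdot\one)$. Then $\Psi X_a\simeq\sM_a\cdot Y$, so for compact $F$ we have an isomorphism of $R$-modules
\[
H_F(X_a)\cong\widetilde M_a\otimes_\Z[F,Y].
\]
The group $\widetilde M_a$ is flat, and $[F,Y]$ is an extension of two $\kappa$-vector spaces. Hence $H_F(X_a)$ is an extension of two coproducts of copies of $M_a$, and it is non-zero whenever $[F,Y]$ is. Since $Y\neq0$, there is a compact $F_0$ with $[F_0,Y]\neq0$.

(3) If $a\notin S$ and $X_a\in\cL_S$, then the identity of $H_{F_0}(X_a)$ is zero by Proposition \ref{prop:wide}(2). This contradicts (2). The converse is clear.
\end{proof}

\subsection{The number of localizing ideals}

\begin{thm}\label{thm:class}
For every set $A$ there are objects $X_a\in\K$, for $a\in A$, such that, for every $S\subseteq A$,
\[
X_a\in\Loc(X_b:b\in S)\quad\Longleftrightarrow\quad a\in S.
\]
Hence every partially ordered set embeds in the class of localizing ideals generated by one object, and these ideals do not form a set.
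\end{thm}
\begin{proof}
Choose a rigid family of graphs indexed by $A$, and apply Lemma \ref{lem:bricks} and Proposition \ref{prop:transport}. We have $\Loc(X_b:b\in S)\subseteq\cL_S$, which gives the equivalence. The ideal $\Loc(X_b:b\in S)$ is generated by $\coprod_{b\in S}X_b$, and every partially ordered set embeds in a power set.
\end{proof}

\begin{cor}\label{cor:bousfield}
The cohomological Bousfield classes of $\K$ do not form a set. In particular, some cohomological Bousfield class is not a Bousfield class.
\end{cor}
\begin{proof}
Let $A$ and $(X_a)$ be as in Theorem \ref{thm:class}. The ideal $\Loc(X_b:b\neq a)$ is coreflective. So there is a triangle $X'\to X_a\to E_a\to\Sigma X'$ with $X'$ in this ideal and $E_a$ right orthogonal to it. Then $\hom(X_b,E_a)=0$ for $b\neq a$. The map $X_a\to E_a$ is non-zero, since otherwise $X_a$ would be a retract of $X'$. Thus the objects $E_a$ have pairwise different cohomological Bousfield classes. The set $A$ was arbitrary, whereas the Bousfield classes form a set.
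\end{proof}

\subsection{Coreflectivity}

\begin{thm}\label{thm:vopenka}
The following are equivalent:
\begin{enumerate}
\item Vop\v{e}nka's principle holds;
\item every localizing subcategory of $\K$ is coreflective;
\item every localizing ideal of $\K$ is coreflective.
\end{enumerate}
\end{thm}
\begin{proof}
By \cite{CGR14}, Vop\v{e}nka's principle implies that every localizing subcategory of the homotopy category of a stable combinatorial model category is coreflective. Every presentable stable $\infty$-category has such a model \cite[Prop.\,A.3.7.6]{Lur09}, so (1) implies (2). Clearly (2) implies (3).

Suppose that (1) fails. Then Lemma \ref{lem:bricks} and Proposition \ref{prop:transport} apply with a proper class $A$. We show that $\cL_A$ is not coreflective. Put $H:=H_{F_0}$. By Brown representability there are an object $E$ and a homomorphism $\varepsilon\colon H(E)\to\Q/\Z$ such that
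\[
[X,E]\longrightarrow\Hom_\Z(H(X),\Q/\Z),\qquad f\mapsto\varepsilon\circ H(f),
\]
is bijective for all $X$. Assume that $E$ has a coreflection $E'\to E$ onto $\cL_A$. An $A$-filtration of $H(E')$ has only a set of factors, so $H(E')\in\Filt(S)$ for a set $S\subseteq A$.

Choose $a\in A\setminus S$. Since $H(X_a)\neq0$, there is a map $f\colon X_a\to E$ with $H(f)\neq0$. As $X_a\in\cL_A$, this map factors through $E'$. We obtain a non-zero map from $H(X_a)\in\Filt(\{a\})$ to $H(E')\in\Filt(S)$, contradicting Proposition \ref{prop:wide}(2).
\end{proof}

\begin{rmk}
The diagrams that lie pointwise in $\cL_A$ form a sub-prederivator of $\D$ that is closed under extensions, loops and left homotopy Kan extensions. So, in the description of $t$-structures in \cite[Thm.\,A]{Vir18}, coreflectivity cannot be replaced by these closure properties unless Vop\v{e}nka's principle holds. That principle implies the existence of measurable cardinals \cite{AR94}, so it fails, for instance, in the constructible universe.
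\end{rmk}

\subsection{Spectra and commutative rings}

It remains to exhibit square-zero objects.

\begin{eg}\label{eg:spectra}
Let $p$ be a prime and let $I$ be the Brown--Comenetz spectrum representing $X\mapsto\Hom(\pi_0X,\Z/p^\infty)$. It is non-zero and $p$-local, and $I\wedge I=0$ by \cite[Lem.\,7.1]{HP99}. So it is a square-zero object in spectra and in $p$-local spectra. Its inflation is a square-zero object in genuine $G$-spectra, for every finite group $G$.
\end{eg}

The next example is a variant of those in \cite{Nee00,DP08}.

\begin{eg}\label{eg:rings}
Let $\Lambda$ be a commutative ring with elements $x_1,x_2,\dots$ such that $x_1\cdots x_n\notin(x_1^2,\dots,x_n^2)$ for all $n$. Let $K_n\in\mathbf D(\Lambda)$ be the cone of $x_n^2\colon\Lambda\to\Lambda$, and let $u_n\colon\Lambda\to K_n$ represent the class of $x_n$ in $H^0(K_n)$. Then $u_n\otimes u_n=0$. Let $I$ be the colimit of the complexes $K_1\otimes\dots\otimes K_n$ along the maps $\id\otimes u_{n+1}$. The object $I\otimes I$ is a colimit along zero maps, so it vanishes. The classes of $x_1\cdots x_n$ define a non-zero element of $H^0(I)$.
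\end{eg}

\begin{cor}\label{cor:spectra}
Let $\mathcal T$ be the homotopy category of spectra, that of $p$-local spectra, or $\mathbf D(\Lambda)$ for a ring as in Example \ref{eg:rings}, such as $k[x_1,x_2,\dots]$. Then:
\begin{enumerate}
\item $\mathcal T$ has a proper class of localizing subcategories, each generated by one object;
\item some cohomological Bousfield class of $\mathcal T$ is not a Bousfield class;
\item all localizing subcategories of $\mathcal T$ are coreflective if and only if Vop\v{e}nka's principle holds.
\end{enumerate}
In particular, the conjectures of \cite{Hov95} and \cite[\S9]{HP99} recalled in the Introduction are false.
\end{cor}
\begin{proof}
By Examples \ref{eg:spectra} and \ref{eg:rings}, $\mathcal T$ is the homotopy category of a big tensor category with a square-zero object. Apply Theorem \ref{thm:class}, Corollary \ref{cor:bousfield} and Theorem \ref{thm:vopenka}. Since the unit generates $\mathcal T$, localizing ideals and localizing subcategories coincide.
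\end{proof}

\end{document}
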